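\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\thin}{\ensuremath{\mathtt{Thin}}}
\newcommand{\usketch}{\ensuremath{\mathtt{UnwtedSketch}}}
\newcommand{\estimate}{\ensuremath{\mathtt{Estimate}}}
\newcommand{\wsketch}{\ensuremath{\mathtt{Sketch}}}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\softO}{\widetilde{O}}
\DeclareMathOperator{\diam}{diam}
\newcommand{\algbox}[1]{\par\vskip 0.15in\noindent
  \fbox{\begin{minipage}{0.96\textwidth}#1\end{minipage}}\par\vskip 0.15in}

\begin{document}

\title{Spectral Sketches of Hypergraphs in Nearly-Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every weighted hypergraph on $n$ vertices can be compressed to
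$\softO(n/\eps^{2})$ bits from which the Laplacian energy of any given vector
can be estimated, with constant probability, within a factor of $1\pm\eps$.
The bound does not depend on the sizes of the hyperedges. The best previous
bound, obtained by storing a spectral sparsifier, was $\softO(nr/\eps^{2})$
bits for hyperedges of size $r$, and so was quadratic in $n$ in general.

The same sketch estimates the sum of the squared diameters of the hyperedges
in any given metric, the sum of their Steiner tree lengths, and the sum of any
given monotone subadditive function over them. For the $p$-th power energy we
obtain $\softO(n/\eps^{\max(2,p)})$ bits. We show that these bounds are optimal
up to polylogarithmic factors whenever they are subquadratic. For unweighted
hypergraphs with polynomially many hyperedges, the sketch can be built in one
pass within the same space.
\end{abstract}

\section{Introduction}

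A sketch of a graph is a short string from which one can answer questions
about the graph approximately. Sparsifiers are the best known examples. The cut
sparsifiers of Bencz\'ur and Karger~\cite{BK} preserve the weight of every cut,
and the spectral sparsifiers of Spielman and Teng~\cite{ST} preserve every
value of the Laplacian quadratic form. Both occupy a number of bits that is
nearly linear in the number of vertices.

For a weighted hypergraph $H=(V,E,w)$, the role of the quadratic form is played
by the \emph{energy}~\cite{CLTZ,SY}, whose value at $x\in\mathbb{R}^{V}$ is
\begin{equation}\label{eqn:energy}
  \sum_{e\in E} w_{e}\max_{u,v\in e}\,(x_{u}-x_{v})^{2}.
\end{equation}
Let $n=|V|$, and let $r$ be the size of the largest hyperedge, called the
\emph{rank}. Lee~\cite{Lee} and Jambulapati, Liu and Sidford~\cite{JLS} proved
that $O(\eps^{-2}n\log n\log r)$ reweighted hyperedges preserve all energies
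within a factor of $1\pm\eps$; see~\cite{LZ} for recent work on the factor
$\log r$. But each of these hyperedges must be written down. The result is a
sketch of $\softO(nr/\eps^{2})$ bits, where $\softO$ hides powers of
$\log(n/\eps)$, and $r$ can be as large as $n$.

Kapralov, Krauthgamer, Tardos and Yoshida~\cite{KKTY} asked whether a
hypergraph can be compressed to $o(nr)$ bits while preserving its energies.
They proved that, for $r=n^{O(1/\log\log n)}$, it cannot if the sketch must be
correct for all vectors simultaneously. Their bound does not apply to the other
standard guarantee, studied for graphs by Andoni et al.~\cite{ACK}, under which
the sketch need only be correct with good probability \emph{for each} vector.
This guarantee suffices for any polynomial number of non-adaptive queries, as
one may take the median of $O(\log n)$ independent sketches. To our knowledge,
the size of such sketches has remained open, with no upper bound for large $r$
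better than the one given by sparsifiers.

Our main result is that the rank can be removed entirely: $\softO(n/\eps^{2})$
bits suffice for every hypergraph. The proof covers many more queries than
\eqref{eqn:energy}. For a function $g$ from subsets of $V$ to the non-negative
reals, set
\[
  Q_{H}(g)=\sum_{e\in E}w_{e}\,g(e).
\]
We treat two kinds of function. A \emph{diameter power} of exponent $s\geq 1$
has the form $g(A)=\diam(A)^{s}$, where the diameter is measured in an
arbitrary pseudometric on $V$. The energy \eqref{eqn:energy} is the case in
which $s=2$ and the distance from $u$ to $v$ is $|x_{u}-x_{v}|$. A
\emph{diversity}\footnote{The term is due to Bryant and Tupper~\cite{BT}, who
also require $g(A)>0$ when $|A|\geq2$. We do not.} is a function that satisfies
\begin{itemize}
\item[(D.1)] $g(A)=0$ if $|A|\leq1$,
\item[(D.2)] $g(A)\leq g(B)$ if $A\subseteq B$, and
\item[(D.3)] $g(A\cup B)\leq g(A)+g(B)$ if $A\cap B\neq\emptyset$.
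\end{itemize}
Examples include the indicator that $A$ crosses a given cut, the number of
blocks of a given partition that $A$ meets minus one, and the length of the
shortest Steiner tree on $A$ in a given metric. For $p\geq2$, let $\calG_{p}$
consist of all diversities and all diameter powers of exponent at most $p$.

An \emph{$\eps$-sketch} for a class of functions is a randomized encoding of
hypergraphs together with an estimator. For every $H$ and every $g$ in the
class, the estimator, given $g$ and the encoding of $H$, must return a number
in $[(1-\eps)Q_{H}(g),(1+\eps)Q_{H}(g)]$ with probability at least $2/3$. The
encoder does not know $g$.

\begin{theorem}[Main]\label{thm:main}
Fix $p\geq2$, and let $\eps\in(0,1/2)$ and $U\geq4$. Hypergraphs of arbitrary
rank on $n$ vertices with weights in $[1,U]$ have an $\eps$-sketch for
$\calG_{p}$ of
\[
  O\left(n\,\eps^{-p}\log^{2p}(n/\eps)+n\log\log U\right)
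\]
bits. The sketch can be computed in polynomial time.
\end{theorem}

The hypergraph may have exponentially many hyperedges. If it is unweighted and
has $m$ of them, then a sketch can be computed in one pass using
$O(n\eps^{-p}\log^{p}n\log^{p}m)$ bits of memory. We also prove that, for every
fixed $s\geq1$, a sketch for the energy with exponent $s$ needs
$\Omega(n\min(n,\eps^{-\max(2,s)}))$ bits. So the dependence on $n$ and on
$\eps$ is settled for every exponent, up to polylogarithmic factors, throughout
the range in which a subquadratic sketch exists.

\section{The Bigger Picture}

Andoni et al.~\cite{ACK} showed that the for-each guarantee lowers the size of
cut sketches of graphs to $\softO(n/\eps)$, and Jambulapati and
Sidford~\cite{JS} obtained the same bound for spectral sketches. Kogan and
Krauthgamer~\cite{KK} studied sketches of hypergraph cuts, and
Cohen-Addad, Woodruff, Xie and Zhou~\cite{CWXZ} give recent streaming
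algorithms for hypergraph sparsifiers.

For cut queries alone, known tools already avoid the factor $r$. One can apply
a linear sketch for the number of non-zero coordinates to the incidence vectors
of Guha, McGregor and Tench~\cite{GMT}. Similarly, Cohen's min-hash
sketches~\cite{Cohen} estimate the number of hyperedges that meet a given set.
These tools count the hyperedges that cross one threshold of $x$. The energy
also depends on which pairs of thresholds are crossed by the same hyperedge,
and a hyperedge that is negligible in every such count can carry most of the
energy.

Our sketch is not a subhypergraph. It replaces each hyperedge by a sequence of
subsets that approximate it at finer and finer scales, and stores a random
sample of the consecutive pairs in this sequence. The estimate is a signed sum.
Sampling the terms of a telescoping sum at different rates is the idea of
multilevel Monte Carlo~\cite{Giles}. We choose the subsets with the help of
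greedy spanners~\cite{ADDJS} of random samples of the hyperedges. Spanners of
random samples were used to sparsify graphs by Kapralov and
Panigrahy~\cite{KP}, and spanners were used to sparsify hypergraphs by Oko,
Sakaue and Tanigawa~\cite{OST}. Chekuri and Xu~\cite{CX} delete vertices from
hyperedges in order to preserve small connectivities. Our bound on the total
size of the subsets follows the proof of the sampling lemma of Karger, Klein
and Tarjan~\cite{KKT}.

\section{Outline}

Section~\ref{sec:background} fixes notation and proves the inequality through
which we use the structure of the queries. Section~\ref{sec:examples} shows on
an example why storing whole hyperedges fails, and what to store instead. In
Section~\ref{sec:thin} we construct the subsets at a single scale. We combine
the scales in Section~\ref{sec:unweighted} to sketch unweighted hypergraphs,
and we prove Theorem~\ref{thm:main} in Section~\ref{sec:weighted}. The lower
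bounds are in Section~\ref{sec:lower}, and Section~\ref{sec:final} lists the
questions that we leave open.

\section{Background and Notation}\label{sec:background}

Logarithms are to base $2$, and constants hidden in asymptotic notation may
depend on the exponents $p$ and $s$. Hyperedges have at least two vertices. The
hyperedges of a weighted input are distinct. An \emph{unweighted} hypergraph is
a list of hyperedges of weight $1$ in which repetition is allowed, and we
regard two copies of a set as different members of the list. Every
$g\in\calG_{p}$ satisfies (D.1) and (D.2), with the convention
$\diam(\emptyset)=0$. For a random variable $X$ we write
$\|X\|_{2}=(\E X^{2})^{1/2}$.

Let $R$ be a list of hyperedges. We say that $R$ \emph{links $A$ to $B$ in
$\ell$ steps} if for every $u\in A$ there are vertices
$u=u_{0},u_{1},\dots,u_{k}$ with $0\leq k\leq\ell$ and $u_{k}\in B$, and
distinct members $f_{1},\dots,f_{k}$ of $R$ with $u_{i-1},u_{i}\in f_{i}$. We
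call $f_{1},\dots,f_{k}$ a \emph{chain}. For graphs and $s=2$, the second part
of the next lemma comes from the familiar inequality between an edge and a path
(see~\cite{ST}).

\begin{lemma}[Chains]\label{lem:chains}
Suppose that $R$ links $A$ to $B$ in $\ell$ steps, and let
$Z=\sum_{f\in R}g(f)$.
\begin{itemize}
\item[(a)] If $g$ is a diversity, then $g(A)\leq g(B)+Z$.
\item[(b)] If $g$ is a diameter power of exponent $s$, then
  $\diam(A)\leq\diam(B)+2\ell^{1-1/s}Z^{1/s}$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), start with the set $X=B$. Go through the vertices of $A$, traverse the
chain of each one backwards from $B$, and replace $X$ by $X\cup f$ for every
member $f$ that has not been added before. Each such $f$ meets the current $X$,
so by (D.3) it increases $g(X)$ by at most $g(f)$. At the end $A\subseteq X$,
and (D.2) gives the claim.

For (b), the triangle inequality and H\"older's inequality show that the
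distance between the ends of a chain is at most
\[
  \sum_{i=1}^{k}\diam(f_{i})
  \leq \ell^{1-1/s}\Big(\sum_{i=1}^{k}\diam(f_{i})^{s}\Big)^{1/s}
  \leq \ell^{1-1/s}Z^{1/s}.
\]
Apply this to two vertices that realize the diameter of $A$.
\end{proof}

\section{Two examples}\label{sec:examples}

\subsection{Example 1: Storing whole hyperedges}

Let $V$ consist of a set $W$ of $k$ vertices and further vertices
$z_{1},\dots,z_{k}$. Let $e_{i}=\{z_{i}\}\cup A_{i}$, where the $A_{i}$ are
independent random halves of $W$. The indicator vector of $z_{i}$ has energy
$1$, all of which comes from $e_{i}$. So a random reweighted subhypergraph that
is accurate for each vector must retain every $e_{i}$ with probability at least
$2/3$. The expected total size of its hyperedges is $\Omega(n^{2})$.

\subsection{Example 2: Storing subsets and corrections}

In the same hypergraph, fix a vector $x$, let $g(e)$ be the energy of $x$ on
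the set $e$, and let $Q$ be the total energy. With high probability every two
vertices of $W$ lie together in $\Omega(k)$ hyperedges, and so their values
differ by $O(\sqrt{Q/k})$. Choose any $a_{i}\in A_{i}$, and let
\[
  D_{i}=g(e_{i})-g(\{z_{i},a_{i}\}).
\]
The corrections $D_{i}$ cannot be ignored. When $x$ is the indicator of a
typical vertex of $W$, they account for almost all of the energy. However,
$D_{i}^{2}=O(g(e_{i})\,Q/k)$, and hence $\sum_{i}D_{i}^{2}=O(Q^{2}/k)$. Sampling
the corrections at rate $1/(\eps^{2}k)$ therefore estimates their sum with
variance $O(\eps^{2}Q^{2})$. It suffices to store the $k$ pairs
$\{z_{i},a_{i}\}$ and $O(\eps^{-2})$ whole hyperedges.

Here the vertices of $W$ are tied together at one strength, and one round of
corrections is enough. In general we will need a round for every power of two.

\section{Thinning Hyperedges}\label{sec:thin}

The procedure \thin\ reads a list of hyperedges and replaces each by a
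non-empty subset. It also draws a random sample $R$ of the list. A vertex is
left out of its hyperedge only if a short chain in $R$ joins it to a vertex
that was kept. Throughout this section and the next,
\[
  \ell=2\lceil\log n\rceil .
\]

\begin{theorem}[\thin]\label{thm:thin}
Let $q\in(0,1]$, and let $N_{1},N_{2},\dots$ be the output of \thin\ on the
list $e_{1},e_{2},\dots$ with parameter $q$. Then
\begin{itemize}
\item[(T.1)] the graph $F$ always has fewer than $2n$ edges,
\item[(T.2)] $\E\big[\sum_{t}(|N_{t}|-1)\big]\leq 2n/q$, and
\item[(T.3)] for every $t$, the final list $R$ links $e_{t}$ to $N_{t}$ in
  $\ell$ steps.
\end{itemize}
\end{theorem}

\algbox{
$(N_{1},N_{2},\dots)=\thin((e_{1},e_{2},\dots),q)$
\begin{enumerate}
\item Let $F$ be the graph on $V$ with no edges, and let $R$ be the empty list.
\item For $t=1,2,\dots$,
\begin{enumerate}
\item Set $N_{t}=\emptyset$. Go through the vertices of $e_{t}$, and add each
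  to $N_{t}$ if its distance in $F$ from every vertex already in $N_{t}$
  exceeds $\ell$. Output $N_{t}$.
\item With probability $q$, append $e_{t}$ to $R$ and add to $F$ the
  $|N_{t}|-1$ edges of a star on $N_{t}$.
\end{enumerate}
\end{enumerate}
}

The list $R$ is used only in the analysis, and is not stored.

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
We first show that $F$ never has a cycle of length at most $\ell$. A cycle
created in step 2b contains either one edge of the new star or two consecutive
ones. Deleting them leaves a path of older edges between two distinct vertices
of $N_{t}$, and this path has length greater than $\ell$.

Suppose that $F$ had $2n$ edges or more. Repeatedly deleting vertices of degree
at most $2$ would leave a non-empty subgraph of minimum degree at least $3$.
In this subgraph, the non-backtracking walks of length $\ell/2$ from a fixed
vertex have distinct endpoints, as there is no cycle of length at most $\ell$.
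There are more than $2^{\ell/2}\geq n$ such walks, a contradiction. This proves
(T.1).

The set $N_{t}$ is determined before the $t$-th coin is tossed. So the expected
number of edges added in iteration $t$ is $q\,\E[|N_{t}|-1]$. Summing over $t$
and applying (T.1) gives (T.2).

To prove (T.3), let $u\in e_{t}$. By step 2a, some simple path in $F$ of length
at most $\ell$ joins $u$ to a vertex of $N_{t}$. The path contains at most two
edges of each star, and if it contains two then they are consecutive. Replacing
the edges of each star by the member of $R$ that produced that star gives the
required chain.
\end{proof}

\section{Sketching Unweighted Hypergraphs}\label{sec:unweighted}

The algorithm \usketch\ runs \thin\ at geometrically decreasing rates. At level
$j$ the subsets of all the hyperedges together may be about $2^{j}$ times too
large to store, so we store a $2^{-j}$ fraction of them. This multiplies the
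variance by $2^{j}$. We recover that factor because the sample drawn by \thin\
at level $j$ is $2^{j}$ times smaller, which makes the corrections small.

For exponents above $2$ the estimator must also ignore corrections that are
tiny compared with the values being corrected. For $a,b\geq0$ and
$\theta\in(0,1]$, define
\[
  \Delta_{\theta}(a,b)=
  \begin{cases}
    a-b & \text{if } |a-b|\geq\theta\max(a,b),\\
    0 & \text{otherwise.}
  \end{cases}
\]

\begin{theorem}[\usketch]\label{thm:unweighted}
Fix $p\geq2$. Let $\eps\in(0,1)$ and $m\geq2$, and let $H$ be an unweighted
hypergraph with $n$ vertices and at most $m$ hyperedges. Let $L$ be the output
of $\usketch(H,\eps,m)$. Then
\begin{itemize}
\item[(U.1)] the expected number of bits in $L$ is
  $O(n\,\eps^{-p}\log^{p}n\,\log^{p}m)$, and
\item[(U.2)] for every $g\in\calG_{p}$,
  \[
    \|\estimate(L,g)-Q_{H}(g)\|_{2}\leq\eps\,Q_{H}(g).
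  \]
\end{itemize}
Moreover, the algorithm makes one pass over the hyperedges, and its expected
memory obeys the bound in (U.1).
\end{theorem}

\algbox{
$L=\usketch((e_{1},e_{2},\dots),\eps,m)$
\begin{enumerate}
\item Set $J=\lceil\log m\rceil$, \ $\theta=\eps/(2J)$, \
  $C=(2p)^{p}\ell^{p-1}\theta^{2-p}$, \ and $K=\lceil 12CJ/\eps^{2}\rceil$.
\item For $0\leq j<J$, run an independent copy of \thin\ with $q=2^{-j}/K$, and
  call its outputs $N^{j}_{t}$. Set $N^{-1}_{t}=\emptyset$ and
  $N^{J}_{t}=e_{t}$.
\item For every $t$ and every $0\leq j\leq J$, independently with probability
  $2^{-j}$, append the pair $(N^{j}_{t},N^{j-1}_{t})$ to the list $L_{j}$. In
  doing so, replace each set of size one by $\emptyset$, and omit the pair if
  both sets are then empty.
\item Return $L=(L_{0},\dots,L_{J})$.
\end{enumerate}
$X=\estimate(L,g)$
\begin{enumerate}
\item Return $\displaystyle X=\sum_{j=0}^{J}2^{j}\sum_{(A,B)\in L_{j}}
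  \Delta_{\theta}\big(g(A),g(B)\big)$.
\end{enumerate}
}

The next lemma bounds one correction. It is important that the bound is linear
in $g(e)$, so that we can sum it over the hyperedges, and linear in $Z+Z'$, so
that we can take its expectation.

\begin{lemma}[Corrections]\label{lem:corrections}
Let $g\in\calG_{p}$, and let $A,B\subseteq e$. Suppose that $R$ links $e$ to
$A$, and $R'$ links $e$ to $B$, in $\ell$ steps. Let $Z=\sum_{f\in R}g(f)$ and
$Z'=\sum_{f\in R'}g(f)$. Then
\[
  \Delta_{\theta}\big(g(A),g(B)\big)^{2}\leq C\,g(e)\,(Z+Z').
\]
\end{lemma}

\begin{proof}
Write $\Delta$ for $\Delta_{\theta}(g(A),g(B))$. We may assume that
$\Delta\neq0$ and, by symmetry, that $\Delta=g(A)-g(B)>0$. As $A\subseteq e$,
the list $R'$ links $A$ to $B$, and $g(A)\leq g(e)$.

If $g$ is a diversity, then $\Delta\leq g(e)$, and $\Delta\leq Z'$ by
Lemma~\ref{lem:chains}. The claim follows from $C\geq1$.

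Now let $g$ be a diameter power of exponent $s\leq p$. Set $a=\diam(A)$ and
$\delta=\diam(A)-\diam(B)$, so that $0<\delta\leq a$. We have
$\Delta=a^{s}-(a-\delta)^{s}\leq s\,a^{s-1}\delta$, and Lemma~\ref{lem:chains}
gives $\delta^{s}\leq2^{s}\ell^{s-1}Z'$. Thus
\begin{equation}\label{eqn:correction}
  \Delta^{2}\leq s^{2}\,a^{s}\,\delta^{s}\,(a/\delta)^{s-2}
  \leq s^{2}\,2^{s}\,\ell^{s-1}(a/\delta)^{s-2}\cdot g(e)\,Z'.
\end{equation}
If $s\leq2$, then $(a/\delta)^{s-2}\leq1$, and the coefficient of $g(e)Z'$ in
\eqref{eqn:correction} is at most $16\ell\leq C$. If $s>2$, we use the
threshold in the definition of $\Delta_{\theta}$. It gives
$\theta a^{s}\leq\Delta\leq s\,a^{s-1}\delta$, and so $a/\delta\leq s/\theta$.
The coefficient is then at most $(2s)^{s}\ell^{s-1}\theta^{2-s}\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unweighted}]
We begin with (U.1). Let $\sigma_{j}$ be the sum of $|N^{j}_{t}|$ over those
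$t$ for which $|N^{j}_{t}|\geq2$. Such a set has
$|N^{j}_{t}|\leq2(|N^{j}_{t}|-1)$, so (T.2) gives
$\E\,\sigma_{j}\leq4nK2^{j}$ for $0\leq j<J$. Also,
$\sigma_{J}\leq mn\leq2^{J}n$. The set $N^{j}_{t}$ is selected for $L_{j}$ with
probability $2^{-j}$ and, if $j<J$, for $L_{j+1}$ with probability $2^{-j-1}$.
These choices are independent of the set. So the expected number of vertex
names in $L$ is at most
\[
  \frac32\sum_{j=0}^{J}2^{-j}\,\E\,\sigma_{j}
  \leq\frac32\,(4nKJ+n)\leq 8nKJ .
\]
Every stored pair contains a name, so $O(\log n)$ bits per name and $O(J)$
further bits encode $L$. As $K=O(\ell^{p-1}J^{p-1}\eps^{-p})$, this proves
(U.1).

The copies of \thin\ can be run side by side, with step 3 performed for $e_{t}$
as soon as it arrives. Besides $L$, the algorithm keeps only the $J$ graphs $F$
and the working space for the current hyperedge. By (T.1), the graphs occupy
$O(nJ\log n)$ bits. This proves the claim about memory.

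We now prove (U.2). Let $Q=Q_{H}(g)$ and $X=\estimate(L,g)$, and set
\[
  D_{t,j}=\Delta_{\theta}\big(g(N^{j}_{t}),g(N^{j-1}_{t})\big),
  \qquad
  Y=\sum_{t}\sum_{j=0}^{J}D_{t,j}.
\]
By (D.1), the replacements and omissions in step 3 do not affect $X$. So
$X=\sum_{t,j}2^{j}\xi_{t,j}D_{t,j}$, where $\xi_{t,j}$ is the indicator of the
coin tossed in step 3.

For every $t$, the differences $g(N^{j}_{t})-g(N^{j-1}_{t})$ sum to $g(e_{t})$.
The difference with $j=0$ equals $D_{t,0}$. Each of the other $J$ differences
is within $\theta g(e_{t})$ of $D_{t,j}$, because both sets lie in $e_{t}$.
Therefore we always have
\begin{equation}\label{eqn:bias}
  |Y-Q|\leq J\theta\,Q=\eps Q/2 .
\end{equation}

Condition on the runs of \thin. This fixes the numbers $D_{t,j}$, while the
$\xi_{t,j}$ remain independent. The conditional mean of $X$ is $Y$. As
$\xi_{t,0}=1$, its conditional variance is at most
$\sum_{j=1}^{J}2^{j}\sum_{t}D_{t,j}^{2}$.

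For $0\leq j<J$, let $R_{j}$ be the sample drawn by the $j$-th copy of \thin,
and let $R_{J}$ be empty. Then $R_{j}$ links $e_{t}$ to $N^{j}_{t}$ in $\ell$
steps. For $j<J$ this is (T.3), and for $j=J$ it holds with chains of length
zero. Let $Z_{j}=\sum_{f\in R_{j}}g(f)$. For $1\leq j\leq J$,
Lemma~\ref{lem:corrections} gives
\[
  \sum_{t}D_{t,j}^{2}\leq C\,(Z_{j}+Z_{j-1})\sum_{t}g(e_{t})
  =C\,Q\,(Z_{j}+Z_{j-1}).
\]
Each hyperedge enters $R_{j}$ with probability at most $2^{-j}/K$, so
$\E Z_{j}\leq2^{-j}Q/K$. Removing the conditioning, we obtain
\begin{equation}\label{eqn:variance}
  \E(X-Y)^{2}\leq CQ\sum_{j=1}^{J}2^{j}\,\E[Z_{j}+Z_{j-1}]
  \leq\frac{3CJ}{K}\,Q^{2}\leq(\eps Q/2)^{2}.
\end{equation}
Property (U.2) follows from \eqref{eqn:bias}, \eqref{eqn:variance} and the
triangle inequality.
\end{proof}

To obtain a one-pass $\eps$-sketch with a worst-case bound on its memory, run
\usketch\ with accuracy $\eps/4$ and abandon the run if it uses more than $8$
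times the bound on its expected memory. By the inequalities of Chebyshev and
Markov, the probability of failure is at most $1/16+1/8$.

\section{Sketching Weighted Hypergraphs}\label{sec:weighted}

The factor $\log^{p}m$ in Theorem~\ref{thm:unweighted} is harmless when $m$ is
polynomial in $n$. It is not harmless if there are exponentially many
hyperedges, or if we represent very large weights by repetition. The algorithm
\wsketch\ removes both difficulties.

It first samples polynomially many hyperedges, with probabilities like those of
Soma and Yoshida~\cite{SY}. For distinct vertices $u$ and $v$, let $W_{uv}$ be
the total weight of the hyperedges that contain both, and set
\[
  \rho_{e}=\sum_{\{u,v\}\subseteq e}\frac{w_{e}}{W_{uv}},
  \qquad
  \rho=\sum_{e\in E}\rho_{e}.
\]
We assume that $E$ is non-empty. Then $\rho$ is the number of pairs that lie in
some hyperedge, so $1\leq\rho\leq n^{2}$.

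The algorithm then divides the sample into classes by weight. Before sketching
a class, it contracts the hyperedges that are much heavier. This is how
Bencz\'ur and Karger~\cite{BK} and Spielman and Teng~\cite{ST} handle arbitrary
weights in graphs.

\algbox{
$\wsketch(H,\eps)$
\begin{enumerate}
\item Set $\eta=\eps/20$, \ $M=\lceil n^{2}/\eta^{2}\rceil$, \
  $\Gamma=\lceil M(4pn/\eta)^{p}\rceil$, \ and $m=\lceil M\Gamma/\eta\rceil$.
\item Form $H'$ by drawing $M$ hyperedges independently, choosing $e$ with
  probability $\rho_{e}/\rho$ and giving it weight
  $w'_{e}=\rho\,w_{e}/(M\rho_{e})$. Keep repeated draws as separate hyperedges.
\item For every integer $i$, let $E_{i}$ consist of the hyperedges of $H'$ with
  $\Gamma^{i}\leq w'_{e}<\Gamma^{i+1}$, and let
  $E_{\geq i}=\bigcup_{k\geq i}E_{k}$. Choose one vertex in each connected
  component of $(V,E_{\geq i+2})$, and let $\pi_{i}$ map every vertex to the one
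  chosen in its component.
\item Let $H_{i}$ be the unweighted hypergraph with
  $\lfloor w'_{e}/(\eta\Gamma^{i})\rfloor$ copies of $\pi_{i}(e)$ for each
  $e\in E_{i}$ such that $|\pi_{i}(e)|\geq2$. Its vertex set $V_{i}$ is the
  union of its hyperedges.
\item For every $i$ with $V_{i}\neq\emptyset$, store $i$, $V_{i}$ and
  $L^{(i)}=\usketch(H_{i},\eta,m)$.
\end{enumerate}
The estimate for a query $g$ is
$\sum_{i}\eta\,\Gamma^{i}\,\estimate(L^{(i)},g)$.
}

\begin{lemma}[Sampling]\label{lem:sampling}
For every $g\in\calG_{p}$, \
$\|Q_{H'}(g)-Q_{H}(g)\|_{2}\leq\eta\,Q_{H}(g)$.
\end{lemma}

\begin{proof}
Let $Q=Q_{H}(g)$. By (D.2), $W_{uv}\,g(\{u,v\})\leq Q$ for every pair. We also
have $g(e)\leq\sum_{\{u,v\}\subseteq e}g(\{u,v\})$. For a diameter power one
term of the sum equals $g(e)$, and for a diversity we apply (D.3) along a star.
Hence $w_{e}g(e)\leq\rho_{e}Q$.

Now $Q_{H'}(g)$ is the average of $M$ independent copies of the variable
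$\rho\,w_{e}g(e)/\rho_{e}$, which has mean $Q$ and lies in $[0,\rho Q]$. The
variance of the average is at most $\rho Q^{2}/M\leq\eta^{2}Q^{2}$.
\end{proof}

\begin{lemma}[Contraction]\label{lem:contraction}
For every outcome of $H'$ and every $g\in\calG_{p}$,
\[
  (1-\eta)^{2}\,Q_{H'}(g)\leq\sum_{i}\eta\,\Gamma^{i}\,Q_{H_{i}}(g)
  \leq(1+\eta)\,Q_{H'}(g).
\]
Moreover, $\sum_{i}|V_{i}|\leq4n$.
\end{lemma}

\begin{proof}
Let $Q'=Q_{H'}(g)$. For $e\in E_{i}$ write $\bar e=\pi_{i}(e)$, and let
$Q''=\sum_{e}w'_{e}\,g(\bar e)$. The list $E_{\geq i+2}$ links $e$ to $\bar e$,
and $\bar e$ to $e$, in $n$ steps. Let $Z_{e}$ be the sum of $g$ over this
list. Its members have weight at least $\Gamma^{i+2}$, while
$w'_{e}<\Gamma^{i+1}$. So
\[
  w'_{e}\,Z_{e}\leq Q'/\Gamma .
\]
If $g$ is a diversity, Lemma~\ref{lem:chains} gives
$|g(\bar e)-g(e)|\leq Z_{e}$, and thus $|Q''-Q'|\leq MQ'/\Gamma\leq\eta Q'$. If
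$g$ is a diameter power of exponent $s\leq p$, the lemma gives
$|\diam(\bar e)-\diam(e)|\leq2nZ_{e}^{1/s}$. By Minkowski's inequality,
\[
  \big|(Q'')^{1/s}-(Q')^{1/s}\big|
  \leq 2n\,(MQ'/\Gamma)^{1/s}\leq\frac{\eta}{2p}\,(Q')^{1/s},
\]
and again $|Q''-Q'|\leq\eta Q'$.

Step 4 discards only sets on which $g$ vanishes. It rounds each remaining
weight down to a multiple of $\eta\Gamma^{i}$, which loses at most an $\eta$
fraction of that weight. This proves the first claim.

For the second, let $c_{i}$ be the number of components of $(V,E_{\geq i})$.
The vertices of $V_{i}$ lie in distinct components of $(V,E_{\geq i+2})$, each
of which is joined to another by a hyperedge of $E_{i}$. So
$|V_{i}|\leq2(c_{i+2}-c_{i})$. The sums of $c_{i+2}-c_{i}$ over even $i$ and
over odd $i$ both telescope, and each is less than $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first bound the size. As $\log m=O(\log(n/\eps))$, property (U.1) and
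Lemma~\ref{lem:contraction} show that the sets $V_{i}$ and the lists $L^{(i)}$
occupy $O(n\eps^{-p}\log^{2p}(n/\eps))$ bits in expectation. Every pair
contained in a hyperedge has $1\leq W_{uv}\leq2^{n}U$, so the weights $w'_{e}$
lie between $1/(n^{2}M)$ and $2^{n}U$. Each stored index $i$ therefore takes
$O(\log n+\log\log U)$ bits, and there are at most $2n$ of them. We abandon the
sketch if its size exceeds $8$ times our bound on its expectation. This happens
with probability at most $1/8$.

Now fix $g\in\calG_{p}$. By Lemma~\ref{lem:sampling} and Chebyshev's
inequality, $Q_{H'}(g)$ is within a factor of $1\pm4\eta$ of $Q_{H}(g)$, except
with probability $1/16$. Condition on $H'$. The restriction of $g$ to the
subsets of $V_{i}$ is a function of the same kind, so (U.2) applies to each
$H_{i}$. By the triangle inequality for $\|\cdot\|_{2}$ and Chebyshev's
inequality, the estimate is within a factor of $1\pm4\eta$ of
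$\sum_{i}\eta\Gamma^{i}Q_{H_{i}}(g)$, except with probability $1/16$.

If none of these three failures occurs, then by Lemma~\ref{lem:contraction} the
estimate lies between
\[
  (1-4\eta)^{2}(1-\eta)^{2}\,Q_{H}(g)\geq(1-\eps)Q_{H}(g)
  \quad\text{and}\quad
  (1+4\eta)^{2}(1+\eta)\,Q_{H}(g)\leq(1+\eps)Q_{H}(g).
\]
This has probability at least $3/4$. For fixed $p$ the number $m$ is polynomial
in $n/\eps$, so every step takes polynomial time.
\end{proof}

Theorem~\ref{thm:main} also applies to families of sets with no graph structure
in view. Call a non-negative function $f$ \emph{monotone subadditive} if
$f(\emptyset)=0$ and $f(A)\leq f(A\cup B)\leq f(A)+f(B)$ for all $A$ and $B$.
This class includes coverage functions, matroid rank functions, and all other
monotone submodular functions that vanish on $\emptyset$.

\begin{corollary}[Subadditive Queries]\label{cor:subadditive}
A family of non-empty subsets of an $n$-element set, with weights in $[1,U]$,
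has an $\eps$-sketch for the class of monotone subadditive functions of
$O(n\eps^{-2}\log^{4}(n/\eps)+n\log\log U)$ bits.
\end{corollary}

\begin{proof}
Add a new vertex $o$ to every set of the family, and sketch the resulting
hypergraph with $p=2$. Given $f$, let $g(A)=f(A-\{o\})$ if $|A|\geq2$, and
$g(A)=0$ otherwise. Properties (D.1) and (D.2) are immediate. Property (D.3) is
trivial when one of the two sets is a singleton, and otherwise follows from
subadditivity. So $g$ is a diversity, and $g(e\cup\{o\})=f(e)$ for every set
$e$ of the family.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

The \emph{$s$-energy} of a vector $x$ is
$\sum_{e}w_{e}\max_{u,v\in e}|x_{u}-x_{v}|^{s}$. When $x$ is the indicator
vector of a set, this is the weight of the corresponding cut.

\begin{theorem}[Lower Bounds]\label{thm:lower}
Let $n\geq4$ and $0<\eps\leq1/40$. For unweighted hypergraphs with $n$ vertices
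and at most $n$ hyperedges,
\begin{itemize}
\item[(L.1)] every $\eps$-sketch for cuts needs
  $\Omega(n\min(n,\eps^{-2}))$ bits, and
\item[(L.2)] for every fixed $s\geq2$, every $\eps$-sketch for $s$-energies
  needs $\Omega(n\min(n,\eps^{-s}))$ bits.
\end{itemize}
\end{theorem}

Cuts are diversities, and they are $s$-energies for every $s$. So (L.1) shows
that the case $p=2$ of Theorem~\ref{thm:main} is nearly optimal for diversities
and for all exponents $s\leq2$, and (L.2) does the same for $p=s\geq2$.

Part (L.1) is close to the lower bound of Liberty, Mitzenmacher, Thaler and
Ullman~\cite{LMTU} for itemset frequency sketches, and Hadamard matrices were
used to decode cut sketches by Cheng et al.~\cite{CLLTWZ}. We give a direct
proof. Both parts rest on the following standard fact.

\begin{lemma}\label{lem:counting}
Let $y$ be uniform in $\{\pm1\}^{N}$. Suppose that a randomized procedure
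encodes $y$ in at most $b$ bits, and that from the encoding we can compute a
vector $\tilde y$ of Euclidean norm $\sqrt N$ such that
$\E\langle\tilde y,y\rangle\geq N/6$. Then $b\geq N/72-1$.
\end{lemma}

\begin{proof}
Fix the coins of the encoder and the decoder so that the inequality still
holds. Then $\tilde y$ ranges over a fixed set $\mathcal{A}$ of at most
$2^{b+1}$ vectors. For each $a\in\mathcal{A}$ we have
$\E\exp(\langle a,y\rangle/6)\leq\exp(N/72)$. By Jensen's inequality,
\[
  \exp(N/36)\leq\E\exp(\langle\tilde y,y\rangle/6)
  \leq\sum_{a\in\mathcal{A}}\E\exp(\langle a,y\rangle/6)
  \leq2^{b+1}\exp(N/72). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For an integer $1\leq k\leq n/4$, divide the vertices into $o$,
$z_{1},\dots,z_{k}$, and a set $W$ of at least $n/2$ others. Choose independent
uniform signs $y_{v,i}$ for $v\in W$ and $1\leq i\leq k$, and let
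\[
  e_{i}=\{o,z_{i}\}\cup\{v\in W: y_{v,i}=1\}.
\]
In both parts we will apply Lemma~\ref{lem:counting} with $N=k|W|$.

For (L.1), let $k$ be the largest power of two that is at most
$\min(n/4,(40\eps)^{-2})$, and take the hypergraph $e_{1},\dots,e_{k}$. By
using the median of a constant number of independent sketches, we may assume
that each query fails with probability at most $1/200$. For $v\in W$ and
$T\subseteq\{1,\dots,k\}$, the cut defined by $\{v\}\cup\{z_{i}:i\notin T\}$
has weight
\[
  k-|T|+\sum_{i\in T}\frac{1+y_{v,i}}{2}\;\leq\;k .
\]
So a successful query determines $\sum_{i\in T}y_{v,i}$ to within $2\eps k$.

Let $h$ be a row of a $k\times k$ Hadamard matrix, and let
$Y_{v,h}=k^{-1/2}\sum_{i}h_{i}y_{v,i}$. Two queries, with $T=\{i:h_{i}=1\}$ and
with its complement, estimate $Y_{v,h}$ to within $4\eps\sqrt k\leq1/10$,
except with probability $1/100$. Let $\tau_{v,h}\in\{\pm1\}$ be the sign of the
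estimate. As $\E Y_{v,h}^{2}=1$ and $\E Y_{v,h}^{4}\leq3$, H\"older's inequality
gives $\E|Y_{v,h}|\geq1/\sqrt3$. The sign is wrong only if
$|Y_{v,h}|\leq1/10$ or a query fails. Bounding the contribution of the failures
by the Cauchy--Schwarz inequality, we get
\[
  \E[\tau_{v,h}Y_{v,h}]\geq\frac{1}{\sqrt3}-\frac{2}{10}-2\sqrt{\frac{1}{100}}
  \geq\frac16 .
\]
Set $\tilde y_{v,i}=k^{-1/2}\sum_{h}\tau_{v,h}h_{i}$. The rows $h$ are
orthogonal, so $\tilde y$ has norm $\sqrt N$. Also,
$\langle\tilde y,y\rangle=\sum_{v,h}\tau_{v,h}Y_{v,h}$. Lemma~\ref{lem:counting}
now gives (L.1).

For (L.2), let $\lambda=4\eps$ and $k=\lfloor\min(n/4,\lambda^{-s})\rfloor$.
Along with each $e_{i}$, include the hyperedge $\{o\}\cup(W-e_{i})$, unless it
is a singleton. Every vertex of $W$ then lies in exactly $k$ hyperedges. To
learn $y_{v,i}$, query the vector that is $-1$ at $z_{i}$, is $\lambda$ at $v$,
and is $0$ elsewhere. If $v\notin e_{i}$, its $s$-energy is
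\[
  a=1+k\lambda^{s}\leq2 .
\]
If $v\in e_{i}$, its $s$-energy is $(1+\lambda)^{s}+(k-1)\lambda^{s}$. This is
at least $a+2\lambda$, because
$(1+\lambda)^{s}\geq1+2\lambda+\lambda^{2}\geq1+2\lambda+\lambda^{s}$. As
$2\eps a\leq\lambda<2\lambda(1-\eps)$, we have
\[
  (1+\eps)\,a<(1-\eps)(a+2\lambda).
\]
So the answer to the query yields a sign $\tilde y_{v,i}$ that equals $y_{v,i}$
with probability at least $2/3$. Then $\E\langle\tilde y,y\rangle\geq N/3$, and
Lemma~\ref{lem:counting} gives (L.2).
\end{proof}

\section{Final Remarks}\label{sec:final}

Our upper and lower bounds differ by logarithmic factors. For the energy
\eqref{eqn:energy} of an unweighted hypergraph the gap is $\log^{2}n\log^{2}m$.
One factor of $\log n$ is the length of the chains, and the other is the cost
of naming a vertex. The number of levels enters once through the variance and
once through the size. We do not know which of these factors are necessary.

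The hypergraphs in Theorem~\ref{thm:lower} have large rank. For small rank the
dependence on $\eps$ can be better, as it is for graphs~\cite{ACK,JS}. The
theorem also stops at $n^{2}$ bits, and we have not determined the optimal size
when $\eps^{-\max(2,s)}$ is much larger than $n$.

Finally, \thin\ makes choices that depend on the hyperedges it has already
seen, so our streaming algorithm does not support deletions. It would be
interesting to know whether there is a linear sketch for the energy whose size
is nearly linear in $n$ and independent of the rank.

\end{document}
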